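# Covering Density, Partial Covering, and Polytopal Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take $N$ congruent caps on the unit sphere of $\mathbb R^d$, each of normalized measure $p<\frac12$. If they cover the sphere, then
$$Np\ge \frac{d}{2e}-c\ln^2 d .$$
Whatever their position, they leave uncovered a set of measure at least
$$e^{-Np}-c\left(p^{1/9}+d^{-1/2}\ln^{3/2}d\right).$$
So random caps are asymptotically optimal partial coverings. As a consequence we determine, up to a factor tending to $1$, the least volume of a polytope with $N\ge4^d$ facets that contains the ball. We also show that the Dirichlet–Voronoi constant is
$$\operatorname{div}_n=\frac1{2\pi e}\bigl(n+\ln(\pi n)-2\gamma+o(1)\bigr),$$
where $\gamma$ is Euler's constant.

## 1. Introduction

The density of a family of $N$ caps of normalized measure $p$ on the sphere $\partial B_2^d$ is the number $\theta=Np$. Two problems concern us. The first is how small the density of a covering can be. The second is how much of the sphere a family of given density can cover.

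Rogers [R] constructed economical coverings. Böröczky and Wintsche [BW] showed that density $cd\ln d$ can be achieved for caps of every radius; see also Dumer [D]. In the other direction, Coxeter, Few, and Rogers [CFR] proved that a covering of $\mathbb R^d$ by congruent balls has density at least $(e^{-3/2}+o(1))d$. Their argument extends to caps whose radius is at most of order $d^{-1/2}$ [BW]. A lower bound of order $d$ has been conjectured for all radii (see [BW] and [Bö, Chapter 6]). As far as we know, it was open for caps of fixed radius. Theorem 2.1 proves it.

The second problem goes back to Erdős, Few, and Rogers [EFR]. They showed that congruent balls of density $1$ cover at most about $92$ percent of a space of large dimension. Random balls cover the proportion $1-\frac1e$. Hoehner and Kur [HK₂] asked whether random caps are asymptotically optimal on the sphere. They proved this for antipodal families of $N=e^{o(\sqrt d)}$ caps. Theorem 3.1 proves it without symmetry and without an upper bound on $N$. Corollary 3.2 gives the sharp constant in the problem of [EFR].

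Both problems are related to polytopal approximation. Let $K$ have a $C^2$-boundary with positive curvature $\kappa$. Gruber [Gr] showed that the least value of $\operatorname{vol}_d(P\setminus K)$, over polytopes $P\supset K$ with at most $N$ facets, is asymptotically equal to
$$\frac12\operatorname{div}_{d-1}\left(\int_{\partial K}\kappa^{\frac1{d+1}}\right)^{\frac{d+1}{d-1}}N^{-\frac2{d-1}}\qquad(N\to\infty).\tag{1.1}$$
The number $\operatorname{div}_n$ is also the constant of optimal quadratic quantization in $\mathbb R^n$. Zador's bounds [Z] are
$$\frac n{n+2}\le \operatorname{div}_n\operatorname{vol}_n(B_2^n)^{2/n}\le\Gamma\left(1+\frac2n\right).\tag{1.2}$$
They determine $\operatorname{div}_n$ up to a bounded additive term; see also [HK₁]. We identify this term in Section 4. For polytopes in arbitrary position, which we do not treat, see [K] and [GHK].

In related work, Schütt [S] compares a polytope $P\supset K$ with the illumination body
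$$K^t=\{x:\operatorname{vol}_d([x,K]\setminus K)\le t\},$$
and estimates what is cut from $K^t$ by a sum with one term for each facet. The illumination bodies of $B_2^d$ are concentric balls, and tangent hyperplanes of $B_2^d$ cut congruent caps from their boundaries. In this case the sum over the facets is the density.

Applied to the measure of the caps, such a sum gives only the trivial bounds. Our estimates also have one term per facet, but we pass to a section of the polytope by a random affine hyperplane. There we estimate two other quantities: the largest squared norm (Lemma 2.2) and the logarithm of the Gaussian measure (Lemma 3.4).

We write $\sigma$ for the normalized surface measure on $\partial B_2^d$, and
$$C(u,h)=\{x\in\partial B_2^d:\langle x,u\rangle\ge h\},\qquad S(h)=\sigma(C(u,h)),\qquad \beta(h)=-\frac{hS'(h)}{S(h)}.$$
The standard normal density and distribution function are $\varphi$ and $\Phi$, and $\bar\Phi=1-\Phi$. The standard Gaussian measure on an $n$-dimensional Euclidean space is $\gamma_n$. Whenever $d$ and $n$ appear together, $n=d-1$. The letter $c$ denotes positive absolute constants, which may change from line to line.

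## 2. The Covering Density

**Theorem 2.1.** *Let $d\ge3$ and $0<h<1$. If the caps $C(u_1,h),\dots,C(u_N,h)$ cover $\partial B_2^d$, then*
$$N\,S(h)\ge\frac d{2e}-c\ln^2d .$$

Every covering has density at least $1$. Hence the density is at least a constant multiple of $d$, for all dimensions and all radii. Equivalently, a polytope between $hB_2^d$ and $B_2^d$ has at least $cd/S(h)$ vertices.

No bound of larger order holds for all radii. The vectors $\pm e_i$ give a covering with $h=d^{-1/2}$ and density
$$(2\bar\Phi(1)+o(1))\,d\approx0.317\,d .$$
For very small caps our constant $\frac1{2e}$ is smaller than the constant $e^{-3/2}$ of [CFR]. For caps of fixed radius, a factor $\ln d$ remains between the lower and the upper bound.

The first lemma is modelled on the edge walk of Lovett and Meka [LM]. A maximum principle takes the place of the random walk.

**Lemma 2.2.** *Let $u_1,\dots,u_N$ be unit vectors in $\mathbb R^n$, let $t_1,\dots,t_N>0$, and let*
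$$Q=\{z:\langle z,u_i\rangle\le t_i\text{ for all }i\}.$$
*Then*
$$\sup_{z\in Q}\|z\|^2\ge n-2\sum_{i=1}^N\int_0^1\bar\Phi\left(\frac{t_i}{\sqrt s}\right)ds .$$

*Proof.* We may assume that $Q$ is bounded. Let $Z$ be a standard normal variable and put
$$w(t,s)=2\,\mathbb E(\sqrt sZ-t)_+^2 .$$
Then $w(t,0)=0$ for $t\ge0$, and for $s>0$
$$\partial_sw=\tfrac12\partial_t^2w=2\bar\Phi(t/\sqrt s).$$
Put $r_i(z)=t_i-\langle z,u_i\rangle$ and fix $\varepsilon>0$. The function
$$V(z,s)=\|z\|^2+(n-\varepsilon)s-\sum_{i=1}^Nw(r_i(z),s)$$
attains its maximum on $Q\times[0,1]$ at some point $(z,s)$. Suppose that $s>0$. Then $\partial_sV(z,s)\ge0$.

Let $I=\{i:r_i(z)=0\}$, and let $E$ be the orthogonal complement of $\{u_i:i\in I\}$. Small displacements of $z$ parallel to $E$ stay in $Q$. Therefore the Hessian of $V(\cdot,s)$ has nonpositive trace on $E$:
$$2\dim E\le4\sum_{i\notin I}\bar\Phi\left(\frac{r_i(z)}{\sqrt s}\right)\|P_Eu_i\|^2 ,$$
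where $P_E$ is the orthogonal projection onto $E$. Since $\dim E\ge n-|I|$ and $2\bar\Phi(0)=1$, it follows that
$$n\le 2\sum_{i=1}^N\bar\Phi\left(\frac{r_i(z)}{\sqrt s}\right).$$
This says that $\partial_sV(z,s)\le-\varepsilon$, a contradiction.

Hence the maximum is attained at $s=0$, and $V(0,1)\le\max_{z\in Q}\|z\|^2$. Let $\varepsilon\to0$. ∎

**Lemma 2.3.** *Let $d\ge3$, $0<h<1$, and $\beta=\beta(h)$. Then*

(i) *$S(rh)\le r^{-\beta}S(h)$ for all $r>0$;*

(ii) *$\beta\ge\ln\frac1{2S(h)}$.*

*Proof.* Up to a constant factor, $S(h)$ equals $\int_h^1(1-t^2)^{\frac{d-3}2}dt$. The integrand is log-concave on $(-1,1)$. After the substitution $t=e^v$ it becomes $e^v(1-e^{2v})^{\frac{d-3}2}$, which is log-concave on $(-\infty,0)$.

Tail integrals of log-concave functions are log-concave. So $\ln S(e^v)$ and $\ln S(t)$ lie below their tangents. The first function gives (i). The second, evaluated at $t=0$, gives (ii). ∎

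We now describe the sections that are used in both main proofs. Let caps $C(u_i,h)$, $i=1,\dots,N$, be given, and put $\theta=NS(h)$ and $\beta=\beta(h)$. For $\tau>0$ and $0<\delta<n$ put
$$R=\sqrt{1+\tau^2(n-\delta)},\qquad \lambda=\frac{\beta\tau^2}{2R^2}=\frac{\beta(1-R^{-2})}{2(n-\delta)} .\tag{2.1}$$
For $x\in\partial B_2^d$ let
$$Q(x)=\{z\in x^\perp:\langle x+\tau z,u_i\rangle\le Rh\text{ for all }i\}.$$
We disregard the finitely many points $x=\pm u_i$. Then $Q(x)$ is a polyhedron in the $n$-dimensional space $x^\perp$. Its defining inequalities have unit normals $P_{x^\perp}u_i/\|P_{x^\perp}u_i\|$ and right hand sides
$$t_i(x)=\frac{Rh-\langle x,u_i\rangle}{\tau\|P_{x^\perp}u_i\|}.$$

**Lemma 2.4.** (i) *If $z\in Q(x)$ and $\|z\|^2>n-\delta$, then $\frac{x+\tau z}{\|x+\tau z\|}$ lies in none of the caps.*

(ii) *If $\lambda\le\frac14$ and $0<s\le1$, then*
$$\int\sum_{i=1}^N\bar\Phi\left(\frac{t_i(x)}{\sqrt s}\right)d\sigma(x)\le\theta\exp\left(\lambda\delta+2\lambda^2n-(1-s)\lambda n\right).$$

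*Proof.* (i) We have $\|x+\tau z\|>R$ and $\langle x+\tau z,u_i\rangle\le Rh$ for all $i$.

(ii) Let $x$ have distribution $\sigma$. Given $x$, let $g$ be a standard Gaussian vector in $x^\perp$. The integral of the $i$-th summand is the probability that
$$\langle x+\tau\sqrt s\,g,u_i\rangle\ge Rh .$$
The vector $x+\tau\sqrt s\,g$ has a rotation invariant distribution, and its length is $R_s=(1+\tau^2s\|g\|^2)^{1/2}$. By Lemma 2.3(i), the probability is
$$\mathbb E\,S(Rh/R_s)\le S(h)\,\mathbb E(R_s/R)^\beta .$$
From $1+y\le e^y$ we obtain
$$\left(\frac{R_s}R\right)^\beta=\left(1+\frac{\tau^2(s\|g\|^2-n+\delta)}{R^2}\right)^{\beta/2}\le\exp\left(\lambda(s\|g\|^2-n+\delta)\right).$$
Finally, $-\ln(1-y)\le y+y^2$ for $y\le\frac12$, so that
$$\mathbb E\,e^{\lambda s\|g\|^2}=(1-2\lambda s)^{-n/2}\le e^{\lambda sn+2\lambda^2n}.\qquad∎$$

*Proof of Theorem 2.1.* We may assume that $d$ exceeds an absolute constant and that $\theta\le d$. Put
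$$R=d^{2/\beta},\qquad \mu=1+\frac\beta2(1-R^{-2}),\qquad\delta=\frac n\mu,\qquad\tau^2=\frac{R^2-1}{n-\delta}.$$
Then
$$1<\mu\le1+\beta\ln R=1+2\ln d .$$
By (2.1) we have $\lambda=\mu/n$. In particular $\lambda\delta=1$ and $\lambda\le\frac14$.

Let $G$ be the set of those $x$ for which all $t_i(x)$ are positive. By Lemma 2.3(i),
$$1-\sigma(G)\le NS(Rh)\le\theta R^{-\beta}\le\frac1d .$$
The caps cover the sphere, so Lemma 2.4(i) shows that $\|z\|^2\le n-\delta$ on $Q(x)$. For $x\in G$, Lemma 2.2 therefore gives
$$\frac n\mu=\delta\le2\int_0^1\sum_{i=1}^N\bar\Phi\left(\frac{t_i(x)}{\sqrt s}\right)ds .$$
We integrate over $G$ and apply Lemma 2.4(ii):
$$\left(1-\frac1d\right)\frac n\mu\le2\theta e^{1+2\mu^2/n}\int_0^1e^{-(1-s)\mu}ds\le\frac{2e\theta}\mu\,e^{2\mu^2/n}.$$
Consequently
$$\theta\ge\frac n{2e}\left(1-\frac1d\right)\left(1-\frac{2\mu^2}n\right)\ge\frac d{2e}-c\ln^2d .\qquad∎$$

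## 3. The Uncovered Set

**Theorem 3.1.** *Let $d\ge3$, $0<h<1$, and $p=S(h)$. For all $u_1,\dots,u_N\in\partial B_2^d$,*
$$\sigma\left(\partial B_2^d\setminus\bigcup_{i=1}^NC(u_i,h)\right)\ge e^{-Np}-c\left(p^{1/9}+\frac{\ln^{3/2}d}{\sqrt d}\right).$$

If the centers are independent and uniformly distributed, the expected uncovered measure is $(1-p)^N\le e^{-Np}$. Now fix the density $\theta$, and let $d$ and $N$ tend to infinity in any manner. Then the largest measure that $N$ congruent caps of density $\theta$ can cover tends to
$$1-e^{-\theta}.$$
Both limits are needed, since two hemispheres cover any sphere and congruent arcs tile the circle.

The theorem carries over to Euclidean space.

**Corollary 3.2.** *Let $W$ be a cube in $\mathbb R^n$, $n\ge2$. Finitely many congruent balls of total volume $\theta\operatorname{vol}_n(W)$ leave uncovered a subset of $W$ of volume at least*
$$\left(e^{-\theta}-c\,n^{-1/2}\ln^{3/2}n\right)\operatorname{vol}_n(W).$$

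Many small balls with random centers show that $e^{-\theta}$ cannot be replaced by a larger number.

The proof of the theorem needs a version of the Khatri–Šidák inequality [Kh, Ši] for halfspaces instead of symmetric strips. It involves the following function.

**Lemma 3.3.** *There is a smooth, decreasing, convex function $\psi:(0,\infty)\to(0,\infty)$ with $\psi(t)\to\infty$ as $t\to0$, such that*
$$\frac{\psi''(t)}{1+\psi''(t)}=-t\psi'(t)\qquad(t>0),\tag{3.1}$$
$$\psi(t)\le\bar\Phi(t)+c\,\bar\Phi\left(\frac{2t}{\sqrt3}\right)\qquad(t\ge1).\tag{3.2}$$

*Proof.* For $v\in\mathbb R$ put
$$m(v)=\frac{\varphi(v)}{\Phi(v)},\qquad T(v)=v+m(v).$$
Then $m'=-mT$ and $T'=1-mT$. The numbers $T(v)$ and $T'(v)$ are the mean and the variance of $v-Z$ conditioned on $Z\le v$, where $Z$ is standard normal. So both are positive, and $0<mT<1$. As $v\to-\infty$ we have $m>-v\to\infty$, and hence $T\to0$. Thus $T$ is a diffeomorphism of $\mathbb R$ onto $(0,\infty)$.

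Define
$$\psi(T(v))=-\ln\Phi(v)-\tfrac12m(v)^2 .$$
Differentiation gives
$$\psi'(T)=-m,\qquad\psi''(T)=\frac{mT}{1-mT}.$$
This proves (3.1) and shows that $\psi$ is decreasing and convex. It tends to $0$ at infinity, so it is positive. Moreover,
$$\psi(T)=\ln(\sqrt{2\pi}\,m)+\tfrac12T^2-mT\ge\ln m-1,$$
which tends to infinity as $T\to0$.

Now let $t=T(v)\ge1$. Since $T(0)=m(0)<1$, we have $v>0$ and $m(v)<1$. Hence $v\ge t-1$ and $m(v)\le2\varphi(t-1)$. Also
$$\ln\Phi(t)-\ln\Phi(v)=\int_v^tm\le m(v)^2 .$$
Therefore
$$\psi(t)\le-\ln\Phi(t)+\tfrac12m(v)^2\le\bar\Phi(t)+\bar\Phi(t)^2+2\varphi(t-1)^2 .$$
Each of the last two terms is at most $e^{-(t-1)^2}$, while $\bar\Phi(2t/\sqrt3)\ge ct^{-1}e^{-2t^2/3}$. This gives (3.2). ∎

The number $e^{-\psi(t)}$ is the mass of a truncated Gaussian density that has been tilted exponentially so as to have mean zero. Centering as a substitute for symmetry goes back to Szarek and Werner [SW]. The next lemma can also be deduced from the Gaussian correlation inequality for centered log-concave functions, due to Nakamura and Tsuji [NT], whose method also uses a heat flow. We claim no novelty for the lemma and include a direct proof.

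**Lemma 3.4.** *Let $Q$ be as in Lemma 2.2. Then*
$$\gamma_n(Q)\ge\exp\left(-\sum_{i=1}^N\psi(t_i)\right).$$

*Proof.* We may assume that $Q$ is bounded. Otherwise we add the $2n$ inequalities $\pm z_j\le L$ and let $L\to\infty$.

Fix $\varepsilon>0$ and put $Q_\varepsilon=Q+\varepsilon B_2^n$. Let $g$ be a standard Gaussian vector and put
$$F(x,s)=-\ln\mathbb P(x+\sqrt s\,g\in Q_\varepsilon).$$
By the heat equation,
$$\partial_sF=\tfrac12\Delta F-\tfrac12\|\nabla F\|^2 .$$
Put $r_i(y)=t_i-\langle y,u_i\rangle$. For $x\in\mathbb R^n$, $y$ in the interior of $Q$, and $0<s\le1$, let
$$D(x,y,s)=F(x,s)-\frac{\|x-y\|^2}{2s}-\sum_{i=1}^N\psi\left(\frac{r_i(y)}{\sqrt s}\right)-\varepsilon s .$$
We show that $D\le0$. The lemma then follows by taking $x=y=0$ and $s=1$, and letting $\varepsilon\to0$.

Suppose that $\sup D>0$. We first check that the supremum is attained. We shift the Gaussian density and use $y+\varepsilon B_2^n\subset Q_\varepsilon$. This gives
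$$\begin{aligned}F(x,s)-\frac{\|x-y\|^2}{2s}&=-\ln\mathbb E\left[e^{\langle x-y,g\rangle/\sqrt s}\,\mathbf 1_{\{y+\sqrt sg\in Q_\varepsilon\}}\right]\\&\le-\ln\mathbb E\left[\cosh\frac{\langle x-y,g\rangle}{\sqrt s}\,\mathbf 1_{\{\|g\|\le\varepsilon/\sqrt s\}}\right].\end{aligned}$$
The last expression is at most $-\ln\mathbb P(\|g\|\le\varepsilon/\sqrt s)$, which is bounded for $s\le1$ and tends to $0$ as $s\to0$. The same expression tends to $-\infty$ as $\|x-y\|\to\infty$, uniformly in $s\le1$. Furthermore, $\psi$ is positive and tends to infinity at $0$. Hence the sets $\{D\ge\eta\}$, $\eta>0$, are compact, and $D$ attains its maximum at some point $(x,y,s)$.

At this point $\partial_sD\ge0$ and $\nabla F=(x-y)/s$. Put $b_i=\psi''(r_i(y)/\sqrt s)$. The gradient terms cancel, and (3.1) gives
$$\partial_sD=\frac12\Delta F-\frac1{2s}\sum_{i=1}^N\frac{b_i}{1+b_i}-\varepsilon .\tag{3.3}$$

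Let $A=\sum_ib_i\,u_i\otimes u_i$. The Hessian of $D$ in $(x,y)$ is nonpositive. Thus, for all $\xi,\zeta\in\mathbb R^n$,
$$s\langle\nabla^2F\,\xi,\xi\rangle\le\|\xi-\zeta\|^2+\langle A\zeta,\zeta\rangle .$$
For $\zeta=(I+A)^{-1}\xi$ the right hand side equals $\langle A(I+A)^{-1}\xi,\xi\rangle$. We take traces and use the operator inequality $I+A\ge I+b_i\,u_i\otimes u_i$:
$$s\,\Delta F\le\sum_{i=1}^Nb_i\langle(I+A)^{-1}u_i,u_i\rangle\le\sum_{i=1}^N\frac{b_i}{1+b_i}.$$
Now (3.3) gives $\partial_sD\le-\varepsilon$, a contradiction. ∎

*Proof of Theorem 3.1.* We first note that, for arbitrary real numbers $t_i$,
$$\gamma_n(Q)\ge\exp\left(-\sum_{i}\bar\Phi(t_i)\right)-c\sum_i\bar\Phi\left(\frac{2t_i}{\sqrt3}\right).\tag{3.4}$$
If some $t_i$ is less than $1$, the right hand side is negative, provided $c$ is large. Otherwise (3.4) follows from Lemma 3.4, from (3.2), and from the inequality $e^{-y-z}\ge e^{-y}-z$ for $y,z\ge0$.

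Let $\theta=Np$, and let $U$ be the measure of the uncovered set. We may assume that $d$ exceeds an absolute constant. We may also assume that
$$\theta\le\min\{\ln d,\ln(1/p)\},\tag{3.5}$$
since otherwise $e^{-\theta}\le\max\{1/d,p\}$ and there is nothing to prove.

Put
$$\delta=2\sqrt{n\ln n},\qquad\mu=\min\{\beta/2,\ 4\ln n\}.$$
As $\tau$ runs through $(0,\infty)$, the number $\lambda$ in (2.1) runs through $\bigl(0,\frac\beta{2(n-\delta)}\bigr)$. So we can choose $\tau$ with $\lambda=\mu/n$. Then $\lambda\le\frac14$, and
$$\eta:=\lambda\delta+2\lambda^2n\le c\,d^{-1/2}\ln^{3/2}d .$$

Let $x$ and $g$ be as in the proof of Lemma 2.4. The point $(x+\tau g)/\|x+\tau g\|$ has distribution $\sigma$. By Lemma 2.4(i), it is uncovered whenever $g\in Q(x)$ and $\|g\|^2>n-\delta$. The Chernoff bound for the $\chi^2$-distribution gives
$$\mathbb P(\|g\|^2\le n-\delta)\le e^{-\delta^2/(4n)}=\frac1n .$$
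Thus
$$U\ge\int\gamma_n(Q(x))\,d\sigma(x)-\frac1n .$$
We insert (3.4) and apply Jensen's inequality to the exponential. Lemma 2.4(ii), with $s=1$ and with $s=\frac34$, then yields
$$U\ge\exp(-\theta e^\eta)-c\,\theta e^{\eta-\mu/4}-\frac1n .$$

The function $v\mapsto\exp(-\theta e^v)$ is $1$-Lipschitz, so the first term is at least $e^{-\theta}-\eta$. By Lemma 2.3(ii) we have $e^{-\mu/4}\le(2p)^{1/8}+\frac1n$. Together with (3.5) this gives
$$\theta e^{-\mu/4}\le(2p)^{1/8}\ln\frac1p+\frac{\ln d}n\le c\left(p^{1/9}+\frac{\ln d}d\right).$$
Since $\eta$ is bounded, the theorem follows. ∎

*Proof of Corollary 3.2.* Let $r$ be the radius of the balls, and let $U$ be the uncovered proportion of $W$. Replacing each center by its nearest point in $W$ does not increase $U$. So we may assume that the centers lie in $W$.

Fix $\eta>0$. Up to a null set, $\partial B_2^{n+1}$ is a disjoint union of finitely many open sets, each of which is a $(1+\eta)$-bi-Lipschitz image of a bounded open subset of $\mathbb R^n$. Tile $\mathbb R^n$ by translates of $\varepsilon W$, and keep the tiles that lie in these subsets. Copy the scaled configuration of centers into each such tile. Around the images of the centers on the sphere, place caps of geodesic radius $(1+\eta)\varepsilon r$.

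These caps have density at most $(1+\eta)^{2n}\theta$. As $\varepsilon\to0$, the measure of a single cap tends to $0$, and the uncovered measure is at most $(1+\eta)^{2n}U+o(1)$. Apply Theorem 3.1, and let first $\varepsilon$ and then $\eta$ tend to $0$. ∎

## 4. The Circumscribed Polytope

Let $V(d,N)$ be the least volume of a polytope that contains $B_2^d$ and has at most $N$ facets.

**Theorem 4.1.** *Let $d\ge5$ and $N\ge4^d$. Define $h$ by $S(h)=1/N$, and put $a=d/\beta(h)$. Then $0<a\le1$ and*
$$\left|\frac{V(d,N)}{\operatorname{vol}_d(h^{-1}B_2^d)}-\Gamma(1+a)\right|\le c\,a\,\frac{\ln^{5/2}d}{\sqrt d}.$$

The ball $h^{-1}B_2^d$ is the illumination body of $B_2^d$ from whose boundary each tangent hyperplane of $B_2^d$ cuts the proportion $1/N$. Simply adding the measures of the caps would give the lower bound $\frac1{1+a}$ in place of $\Gamma(1+a)$.

Let us compare the theorem with (1.1). For fixed $d$ and $N\to\infty$,
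$$1-h^2\sim\varepsilon_N:=\left(\frac{\operatorname{vol}_n(\partial B_2^d)}{N\operatorname{vol}_n(B_2^n)}\right)^{2/n},\qquad a\sim\frac dn\,\varepsilon_N .$$
Moreover $h^{-d}-1\sim\frac d2\varepsilon_N$ and $\Gamma(1+a)-1\sim-\gamma a$. Since $d\operatorname{vol}_d(B_2^d)=\operatorname{vol}_n(\partial B_2^d)$, formula (1.1) for the ball gives
$$\operatorname{div}_n\operatorname{vol}_n(B_2^n)^{2/n}=1-\frac{2\gamma}n+O\left(\frac{\ln^{5/2}n}{n^{3/2}}\right).$$
The two sides of (1.2) are $1-\frac2n+O(n^{-2})$ and $1-\frac{2\gamma}n+O(n^{-2})$. So Zador's upper bound, which comes from random points, is the correct one to this order. By Stirling's formula,
$$\operatorname{div}_n=\frac1{2\pi e}\left(n+\ln(\pi n)-2\gamma\right)+O\left(\frac{\ln^{5/2}n}{\sqrt n}\right).$$

For the upper bound in the theorem we need a counterpart of Lemma 2.3(i).

**Lemma 4.2.** *For $d\ge3$, $0<h<1$, and $0\le k\le1$,*
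$$\left(\frac{S(k)}{S(h)}\right)^{2/n}\ge1-\frac{\beta(h)}n\left(\frac{k^2}{h^2}-1\right).$$

*Proof.* Put $y=1-k^2$. The substitution $1-t^2=yv$ shows that $S(k)$ is a constant multiple of
$$y^{n/2}\int_0^1v^{\frac{n-2}2}(1-yv)^{-1/2}dv .$$
The integral is an increasing, log-convex function of $y$. So $S(k)^{2/n}$ is the product of $y$ and a positive, increasing, convex function of $y$. It is therefore convex in $k^2$, and it lies above its tangent at $h^2$. ∎

*Proof of Theorem 4.1.* By Lemma 2.3(ii) we have $\beta=\beta(h)\ge\ln(N/2)\ge d$. Thus $a\le1$.

We begin with the lower bound. After moving the facets inward, we may assume that the polytope is
$$P=\{x:\langle x,u_i\rangle\le1,\ i=1,\dots,N\}$$
with unit vectors $u_i$, repetitions being allowed. On the sphere put
$$k(x)=\max_i\langle x,u_i\rangle,\qquad\Theta(x)=NS(k(x)).$$
The radial function of $P$ is $1/k$, and Lemma 2.3(i) gives $k^{-d}\ge h^{-d}\Theta^a$. Hence
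$$\frac{\operatorname{vol}_d(P)}{\operatorname{vol}_d(h^{-1}B_2^d)}\ge\int\Theta^a\,d\sigma=\int_0^\infty a\theta^{a-1}\sigma(\Theta>\theta)\,d\theta .\tag{4.1}$$

For $\theta<N/2$, the set $\{\Theta>\theta\}$ is the set left uncovered by the caps of measure $\theta/N$ with centers $u_i$. Its measure is at least $1-\theta$. This bound and Theorem 3.1 give
$$e^{-\theta}-\sigma(\Theta>\theta)\le\begin{cases}\theta^2/2,&\theta\le1/d,\\ c\,d^{-1/2}\ln^{3/2}d,&1/d\le\theta\le\ln d,\\ e^{-\theta},&\theta\ge\ln d.\end{cases}$$
We have $\theta^{a-1}\le\max\{1/\theta,1\}$ and $\int_0^\infty a\theta^{a-1}e^{-\theta}d\theta=\Gamma(1+a)$. So (4.1) is at least
$$\Gamma(1+a)-c\,a\,d^{-1/2}\ln^{5/2}d .$$

For the upper bound, let $M=N-2d$ and choose $u_1,\dots,u_M$ independently with distribution $\sigma$. Put
$$P=[-1,1]^d\cap\{x:\langle x,u_i\rangle\le1,\ i=1,\dots,M\}.$$
Fix a direction $x$. Let $\rho$ be the radial function of $P$ at $x$, and put $k=\max_{i\le M}\langle x,u_i\rangle$ and $\Theta=NS(k)$. It suffices to show that
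$$h^d\,\mathbb E\rho^d\le\Gamma(1+a)+\frac{ca}d .\tag{4.2}$$
The variables $S(\langle x,u_i\rangle)$ are independent and uniform on $[0,1]$. Therefore
$$\mathbb P(\Theta\le\theta)\le\theta,\qquad\mathbb P(\Theta>\theta)\le e^{-\theta M/N}\le e^{-\theta/2}.\tag{4.3}$$

Put $\Lambda=\frac n2(\Theta^{2/n}-1)$, and consider first the event $a\Lambda\le d/4$. If $k$ were nonpositive, Lemma 4.2 at the point $0$ would give $a\Lambda\ge d/2$. So $k>0$, and the same lemma gives $k^2\ge h^2(1-2a\Lambda/d)$. Since $\rho\le1/k$,
$$h^d\rho^d\le e^X,\qquad X=a\Lambda+\frac{2a^2\Lambda^2}d .$$
For $n\ge4$ we have
$$-\frac n2\le\Lambda\le2\sqrt\Theta,\qquad|\Lambda|\le|\ln\Theta|\sqrt{1+\Theta},\qquad0\le\Lambda-\ln\Theta\le\frac{1+\Theta}n\ln^2\Theta .$$
On the event under consideration it follows that
$$X\le3\sqrt\Theta,\qquad0\le X-a\ln\Theta\le\frac{3a}n(1+\Theta)\ln^2\Theta ,$$
and hence
$$e^X\le\Theta^a+\frac{3a}n(1+\Theta)e^{3\sqrt\Theta}\ln^2\Theta .$$
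By (4.3), the right hand side has expectation at most
$$\left(\frac NM\right)^a\Gamma(1+a)+\frac{ca}d\le\Gamma(1+a)+\frac{ca}d .$$

On the event $a\Lambda>d/4$ we have
$$\Theta\ge\left(1+\frac1{2a}\right)^{n/2}\ge\left(\frac32\right)^{\frac n2-1}+\frac1{2a}.$$
By (4.3), this event has probability at most $4a\exp\bigl(-\frac12(3/2)^{\frac n2-1}\bigr)$. Since $\rho\le\sqrt d$, it contributes at most $ca/d$ to $h^d\,\mathbb E\rho^d$. This proves (4.2). ∎
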